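\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\pth}{\mathrm{path}}
\newcommand{\Dyes}{\mathcal{D}_{\mathrm{yes}}}
\newcommand{\Dno}{\mathcal{D}_{\mathrm{no}}}
\newcommand{\Step}{\mathsf{Step}}
\newcommand{\Child}{\mathsf{Child}}
\newcommand{\Eval}{\mathsf{Eval}}
\newcommand{\Coin}{\mathsf{Coin}}
\newcommand{\Prop}{\mathsf{Propose}}
\newcommand{\Samp}{\mathsf{Sample}}

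\title{The Pass--Space Exponent of Approximating Max-Cut}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How much memory does a $k$-pass streaming algorithm need in order to $(1/2+\eps)$-approximate the Max-Cut value of an $n$-vertex graph? Fei, Minzer and Wang proved a lower bound of $\Omega_\eps(n^{1/3}/k)$ and later improved it to $\Omega_\eps(\sqrt n/k)$. It was open whether the truth is $\sqrt n/k$, $n/k$, or something in between.

We show that it lies in between: the least possible product of passes and space is
\[
n^{1/2+\Theta(\eps/\log(1/\eps))}.
\]
The lower bound holds for every number of passes. It comes from a noisy version of the Distributional Implicit Hidden Partition problem, in which the players can find many cycles but learn almost nothing from them. The upper bound holds on all graphs and rules out an $\Omega_\eps(n/k)$ lower bound for small $\eps$. It comes from a local simulation of a random walk whose parity signal is amplified everywhere and damped at overloaded vertices.
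\end{abstract}

\section{Introduction}

Max-Cut is the basic test case for approximating constraint satisfaction problems in the streaming model. The edges of a graph $G$ on $[n]$ arrive in an adversarial order, and a small-space algorithm must estimate the size $\mathrm{OPT}$ of a largest cut. Half the number of edges is always a $1/2$-approximation. Kapralov, Khanna and Sudan~\cite{KKS15} showed that doing better in one pass takes $\Omega(\sqrt n)$ space, and Kapralov and Krachun~\cite{KK19} raised this to $\Omega(n)$.

As in those works, graphs may have parallel edges. They have no loops and $m\le \mathrm{poly}(n)$ edges, and we write $\val(G)=\mathrm{OPT}/m$. An $a$-approximation outputs a number in $[a\cdot\mathrm{OPT},\mathrm{OPT}]$ with probability at least $2/3$. All parameters other than $n$ and the number of passes are constants.

\subsection{Multi-pass Streaming Algorithms}

Early multi-pass lower bounds~\cite{AKSY20,AN21} concerned ratios close to $1$. Fei, Minzer and Wang~\cite{FMW25} were the first to treat every ratio $1/2+\eps$. They proved that $k$ passes require $\Omega_\eps(n^{1/3}/k)$ space, and posed linear lower bounds as an open challenge. The best previous bound is from their later paper~\cite{FMW26}:
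\[
\max\big\{\Omega_\eps(\sqrt n/k),\ n\cdot 2^{-O_\eps(k)}\big\}.
\]
It holds even when the yes-instances are bipartite. Under that promise it cannot be improved much, since $O(\log n)$ passes and $O(\sqrt n\log n)$ space suffice to test bipartiteness (Fei and Rubinfeld~\cite{FR26}, improving on~\cite{GR99}). The paper~\cite{FMW26} leaves open whether $\sqrt n$ is the right pass--space tradeoff for approximation. It also asks whether any problem has a tradeoff strictly between $\widetilde\Theta(\sqrt n)$ and $\widetilde\Theta(n)$.

More is known in the weaker adjacency-list query model. There, distinguishing value $1-\eps$ from $1/2+\eps$ takes polynomially more than $\sqrt n$ queries~\cite{Yos11,CKKMP18}; the bound of Chiplunkar et al.~\cite{CKKMP18} is $n^{1/2+\Omega(\eps/\log(1/\eps))}$. Sublinear algorithms are known for expanders and clusterable graphs~\cite{PY23,JK24}. Yoshida~\cite{Yos26} gives tolerant testers for general graphs, which to our knowledge need the fraction of uncut edges to be $O(1/\log n)$. The existence of a sublinear algorithm for general graphs and constant $\eps$ is posed as a problem in~\cite{FR26}.

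\subsection{Main Results}

Our first result passes the square-root barrier for every $\eps$.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that, for all $\eps\in(0,1/2)$ and $k\in\mathbb N$, every randomized $k$-pass $(1/2+\eps)$-approximation algorithm for Max-Cut uses
$\Omega_\eps\big(n^{1/2+c\eps/\ln(1/\eps)}/k\big)$ space.
\end{theorem}

Our second result shows that this exponent is correct up to the value of $c$.

\begin{theorem}\label{thm:upper}
There are absolute constants $C,\eps_0>0$ such that, for all $\eps\in(0,\eps_0]$, Max-Cut has a randomized $(1/2+\eps)$-approximation algorithm that makes $O_\eps(n^{C\eps/\ln(1/\eps)})$ passes and uses $O_\eps(n^{1/2+C\eps/\ln(1/\eps)})$ space.
\end{theorem}

Let $\gamma(\eps)$ be the infimum of all $\gamma$ for which some $(1/2+\eps)$-approximation has $\text{passes}\times\text{space}=O(n^\gamma)$. For $\eps>\eps_0$ one can store the whole graph, so the two theorems give
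\[
\gamma(\eps)=\frac12+\Theta\Big(\frac{\eps}{\log(1/\eps)}\Big)\qquad\text{for all }\eps\in(0,1/2).
\]
For small $\eps$, then, the tradeoff is strictly between $\sqrt n$ and $n$, and a lower bound of $\Omega_\eps(n/k)$ is false.

Two questions remain open. We do not determine the constant in the $\Theta(\cdot)$. Also, our algorithm makes a small polynomial number of passes, and we do not know whether polylogarithmically many passes allow $n^{1-\Omega(1)}$ space.

\paragraph{Maximum Directed Cut:} replacing each edge by two opposite arcs preserves the optimum. Hence Theorem~\ref{thm:lower} also holds for Maximum Directed Cut.

\subsection{Streaming Lower Bounds via Communication Complexity}

We add noise to the Distributional Implicit Hidden Partition problem (DIHP) of~\cite{KK19,FMW25}. The result is a communication analogue of the noisy parity problem of~\cite{CKKMP18}.

Assume $4\mid n$. Let $\Omega$ be the set of matchings $y$ on $[n]$ with $n/4$ edges, where each edge $e$ carries a label $y_e\in\{\pm1\}$. For $x\in\{\pm1\}^n$ and $e=\{u,v\}$, put $x_e=x_ux_v$.

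\begin{definition}[Noisy DIHP]
Each of $K$ players privately holds an element of $\Omega$, and they communicate by broadcasting. The distribution $\Dno$ is uniform on $\Omega^K$. In $\Dyes$ the unlabeled matchings are again uniform and independent. An independent uniform $x\in\{\pm1\}^n$ is drawn, and each label independently equals $x_e$ with probability $(1+\rho)/2$. The \emph{advantage} of a protocol is the absolute difference between its acceptance probabilities under the two distributions.
\end{definition}

\begin{theorem}\label{thm:comm}
Fix $K\ge2$ and $\kappa\in(0,1/2]$, and let $\rho=K^{-\kappa}$. Every protocol for noisy DIHP that communicates at most $n^{1/2+\kappa/11}$ bits has advantage $o(1)$.
\end{theorem}

Appendix~\ref{app} derives Theorem~\ref{thm:lower} from this.

\subsection{Proof Overview}

\subsubsection{The Discrepancy Method in the Presence of Cycles}

We start from the decomposition of~\cite{FMW25}, which splits the knowledge in a transcript into a graph of exposed edges and a pseudorandom remainder. The proofs in~\cite{FMW25,FMW26} need the exposed graph to be acyclic, and this fails beyond $\sqrt n$ bits. We allow cycles and give a cycle or path of length $j$ the weight $\rho^j$. Edges that close cycles turn out to lie far apart, as in the query setting of~\cite{CKKMP18}, so the total weight stays small.

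We then show that small weight forces small discrepancy. Like~\cite{KK19,FMW26}, we use $\ell_1$ information on Fourier coefficients. Here it is paired with a bound on each individual coefficient of the pseudorandom part. Only classical hypercontractivity is needed.

\subsubsection{Damped Walks}

In a graph of value $1-O(\eps)$, the parity of a random walk predicts whether its endpoints are on the same side. After $O(\log n/\log(1/\eps))$ steps this signal has size $n^{-O(\eps/\log(1/\eps))}$, which one can detect through collisions of walks~\cite{GR99}. The difficulty is that tiny bipartite pieces can produce a stronger signal in a graph that has no good cut.

We therefore proceed in rounds. Each round doubles the signal and permanently damps the vertices that have carried a lot of it, in the spirit of multiplicative weights~\cite{AK07}. Because damping only increases, the signal of a good cut survives until many vertices are damped. Conversely, if many vertices are damped, the signal gives a good solution to the Max-Cut semidefinite program. Building such solutions from walk distributions is an idea of~\cite{FR26}.

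The damping at one vertex depends on earlier damping elsewhere. We simulate this recursion exactly, with constant branching per round, by using size-biased sampling as in the theory of branching processes~\cite{LPP95}.

\section{Analyzing Global Protocols}\label{sec:protocols}

In this section we prove Theorem~\ref{thm:comm}, assuming a discrepancy bound that is proved in Section~\ref{sec:disc}. By averaging, protocols may be taken to be deterministic. In both sections $n$ is large, implied constants depend on $K$ and $\kappa$, and
\[
N=n^{1/2+\kappa/10}\le n^{0.55}.
\]

\subsection{Pseudorandomness Notions}

A \emph{restriction} $z$ is a labeled matching with $|z|\le n/4$ edges, and $\Omega_z=\{y\in\Omega:y\supseteq z\}$. For $y\in\Omega_z$, we call the edges of $z$ \emph{exposed} and the other edges of $y$ \emph{hidden}.

\begin{definition}[\cite{FMW25}]
The \emph{potential} of a nonempty set $A\subseteq\Omega_z$ is $\phi(z,A)=|z|+\log_2(|\Omega_z|/|A|)$. The set $A$ is \emph{$z$-global} if every restriction $z'\supseteq z$ satisfies
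\[
\frac{|A\cap\Omega_{z'}|}{|\Omega_{z'}|}\le 2^{|z'|-|z|}\,\frac{|A|}{|\Omega_z|}.
\]
A \emph{global rectangle} is a product $A_1\times\dots\times A_K$, given with restrictions $z_i$ such that $A_i$ is $z_i$-global. Its potential is $\sum_i\phi(z_i,A_i)$. Its \emph{exposed graph} $Z$ is the multigraph union of the $z_i$.
\end{definition}

A uniform $y\in\Omega_z$ has $j$ given pairs among its hidden edges with probability at most $\big((n/4)/\binom{n/2}{2}\big)^j$. So if $A$ is $z$-global, summing over labels gives, for every set $F$ of pairs,
\begin{equation}\label{eq:spread}
\Pr_{y\in A}[\text{all pairs in $F$ are hidden edges of }y]\le(5/n)^{|F|}.
\end{equation}

\subsection{The Decomposition Lemma}

The next lemma is from~\cite{FMW25}; we include the short proof.

\begin{lemma}\label{lem:decomp}
Every $b$-bit protocol can be refined to a protocol with at most $b$ rounds and one speaker per round, with the following properties. After each round, the inputs consistent with the transcript form a global rectangle. In each round the speaker's restriction is extended and the others are unchanged. Under $\Dno$, the expected potential of the final rectangle is at most $3b$.
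\end{lemma}

\begin{proof}
In each round the speaker first sends the next bit of the original protocol. This raises the expected potential by at most $1$. Let $A\subseteq\Omega_z$ be the speaker's set after this bit.

Choose $z'\supseteq z$ to minimize $\phi(z',A\cap\Omega_{z'})$. By minimality, $A\cap\Omega_{z'}$ is $z'$-global. Remove this piece from $A$ and repeat until nothing is left. The speaker then names the piece that contains their input. A piece removed when a fraction $q$ of $A$ remained has potential at most $\phi(z,A)+\log_2(1/q)$. So naming the piece raises the expected potential by at most $\int_0^1\log_2(1/q)\,dq<2$.
\end{proof}

\subsection{The Exposed Graph}

For a multigraph $Z$, define
\[
\cyc(Z)=\sum_{\text{cycles }F}\rho^{|F|},\qquad \pth(Z)=\sum_{\text{paths }F}\rho^{|F|}.
\]
Cycles and paths are simple and nonempty, and two parallel edges form a cycle.

\begin{lemma}\label{lem:exposed}
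Refine a protocol with at most $n^{1/2+\kappa/11}$ bits as in Lemma~\ref{lem:decomp}. With probability $1-o(1)$ under $\Dno$, the final rectangle has potential at most $N$, and its exposed graph satisfies $\cyc(Z)=o(1)$ and $\pth(Z)=o(n)$.
\end{lemma}

\begin{proof}
The bound on the potential follows from Markov's inequality. Call a round \emph{live} if at most $N$ edges are exposed at its end. Then all rounds are live with probability $1-o(1)$. From now on we look only at live rounds, so at most $2N$ vertices are ever touched by exposed edges.

An exposed edge is a \emph{collision} if both its ends were touched before the round that exposes it. The edges exposed in one round are vertex-disjoint. Hence every other edge attaches a new leaf or starts a new component. These edges form a forest $T$ of maximum degree at most $K$, in which the distance between two touched vertices never changes. Put $r=\lfloor\frac14\log_Kn\rfloor$. Balls of radius $r$ in $T$ have at most $2n^{1/4}$ vertices, and $\rho^r=\Theta(n^{-\kappa/4})$.

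\paragraph{Collisions are few and far apart.}
A \emph{slot} is a player together with a pair of vertices. It is \emph{born} at the end of the first round after which both vertices are touched. It is \emph{latent} if, at its birth, it is a hidden edge of that player. Every collision is latent. Given the transcript at the end of a round, the inputs are independent and uniform on global sets. So by~\eqref{eq:spread}, any $j$ distinct slots selected on the basis of that transcript are all hidden edges with conditional probability at most $(5/n)^j$.

We apply this to each slot at its birth. The number $J$ of latent slots has $\E J=O(N^2/n)=O(n^{\kappa/5})$. The expected number of latent slots whose two ends are within $T$-distance $r$ is $O(Nn^{1/4}/n)=o(1)$.

Next we count pairs of distinct latent slots $e,e'$ such that some end of $e$ is within $T$-distance $r$ of some end of $e'$. Say $e$ is born no later than $e'$, and consider the moment at which $e'$ is born.
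\begin{itemize}
\item Suppose $e$ is still hidden. Over the whole protocol there are $O(N^3n^{1/4})$ candidate pairs $(e,e')$. Each has conditional probability at most $(5/n)^2$.
\item Suppose $e$ is already exposed. Then the transcript shows that $e$ is latent. There are $O(JNn^{1/4})$ candidate pairs, and each has conditional probability at most $5/n$.
\end{itemize}
In both cases the expected count is $O(N^3n^{1/4-2})=o(1)$.

So with probability $1-o(1)$ the following hold. There are at most $J\le n^{\kappa/5}\log n$ collisions. The two ends of a collision are at $T$-distance more than $r$, and so are any two ends of distinct collisions.

\paragraph{Summing the weights.}
Let $\beta=2J\rho^r=o(1)$. A cycle contains $j\ge1$ collisions and is determined by their order and orientation. Its $j$ segments in $T$ each have length more than $r$. Therefore $\cyc(Z)\le\sum_{j\ge1}\beta^j=o(1)$.

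The paths in $T$ that start at a given vertex, including the empty one, have total weight at most
\[
\chi:=2n^{1/4}+2N\rho^r=O(N\rho^r).
\]
A path in $Z$ with $j\ge1$ collisions has two such end segments and $j-1$ inner segments of length more than $r$. Therefore
\[
\pth(Z)\le2N\chi+\chi^2\sum_{j\ge1}(2J)^j\rho^{r(j-1)}=O(N^2\rho^r)=O(n^{1-\kappa/20}).\qedhere
\]
\end{proof}

\subsection{Lower Bound for Noisy DIHP}

\begin{lemma}[Discrepancy bound]\label{lem:disc}
Let $\mathcal R$ be a global rectangle of potential at most $N$ whose exposed graph has $\cyc(Z)=o(1)$ and $\pth(Z)=o(n)$. Then $\Dyes(\mathcal R)=(1+o(1))\Dno(\mathcal R)$.
\end{lemma}

The proof is in Section~\ref{sec:disc}.

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
The advantage is at most $\sum_{\mathcal R}(\Dno(\mathcal R)-\Dyes(\mathcal R))_+$, summed over the final rectangles of the refined protocol. By Lemma~\ref{lem:exposed}, the rectangles to which Lemma~\ref{lem:disc} does not apply have total $\Dno$-measure $o(1)$. The others contribute $o(1)$ by Lemma~\ref{lem:disc}.
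\end{proof}

\section{Bounding the Discrepancy of Global Rectangles}\label{sec:disc}

We use two standard forms of hypercontractivity on the Boolean cube~\cite[Chapter 9]{OD14}. For $\tau\in(0,1]$ we have $\sum_S\tau^{|S|}\widehat u(S)^2\le\|u\|_{1+\tau}^2$. If $u$ has degree $d$ and $q\ge2$, then $\|u\|_q\le(q-1)^{d/2}\|u\|_2$.

\subsection{Decay of Fourier Coefficients}

For a $z$-global set $A$, define a function on $\{\pm1\}^n$ by
\[
g_A(x)=\E_{y\in A}\prod_{e\text{ hidden}}(1+\rho y_ex_e).
\]
Its mean is $1$ and its odd levels vanish. Write $y^F=\prod_{e\in F}y_e$. For $|S|=2d$,
\begin{equation}\label{eq:coef}
\widehat{g_A}(S)=\rho^d\sum_{F\text{ perfect matching of }S}\E_{y\in A}\big[\one\{F\text{ is hidden in }y\}\,y^F\big].
\end{equation}

\begin{lemma}\label{lem:tail}
Let $A$ be $z$-global with $\phi(z,A)\le N$, and let $g=g_A$. For all integers $0\le d_0\le7N$,
\[
\|g-g^{\le2d_0}\|_K\le3n^{-(d_0+1)/7}.
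\]
Also, $g$ and $g^{\le 2d_0}$ have $K$-norm at most $2$.
\end{lemma}

\begin{proof}
Draw $y$ uniformly from $A$, and let $M$ be its unlabeled set of hidden edges. Let $\delta_M$ be the fraction of labelings of $M$ that give an element of $A$. Then $\E[1/\delta_M]\le|\Omega_z|/|A|\le2^N$. For $F\subseteq M$, put $b_M(F)=\E[y^F\mid M]$. These numbers are the Fourier coefficients of the density of the labels given $M$. By hypercontractivity and Jensen's inequality, for $\tau\in(0,1]$,
\[
\E\sum_{F\subseteq M}\tau^{|F|}b_M(F)^2\le\E\,\delta_M^{-2\tau/(1+\tau)}\le2^{2\tau N/(1+\tau)}.
\]
Let $p_d$ be the maximum over $|S|=2d$ of the probability that $S$ is a union of edges of $M$. At most one perfect matching of $S$ lies in $M$. So Cauchy--Schwarz applied to~\eqref{eq:coef} gives
\[
\|g^{=2d}\|_2^2\le p_d\,\tau^{-d}\,2^{2\tau N/(1+\tau)}.
\]
Let $D=\lfloor n^{2/3}\rfloor$, so that $N\log n=o(D)$.

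\paragraph{Low degrees.}
Let $1\le d\le D$. By~\eqref{eq:spread}, $p_d\le(2d-1)!!\,(5/n)^d\le(5d/n)^d$. Taking $\tau=d/D$ gives $\|g^{=2d}\|_2^2\le(10n^{-1/3})^d$. Hypercontractivity then gives
\begin{equation}\label{eq:low}
\|g^{=2d}\|_{2K}\le n^{-d/7}.
\end{equation}

\paragraph{High degrees.}
Put $m'=n/4-|z|$ and $n'=n-2|z|$. Levels with $d>m'$ vanish. For $d\le m'$, comparison with the uniform distribution on $\Omega_z$ gives
\[
p_d\le2^N\binom{m'}d\Big/\binom{n'}{2d}\le2^N\Big/\binom{n'-m'}d\le2^{N-d}.
\]
Taking $\tau=1$ and summing over $d>D$, we get $\|g^{>2D}\|_2\le2^{N-D/2}$.

Also $0\le g\le|\Omega_z|/|A|\le2^N$, so $\|g^{>2D}\|_{2K}\le2^{N+1}$ by~\eqref{eq:low}. H\"older's inequality now gives
\[
\|g^{>2D}\|_K\le\|g^{>2D}\|_2^{1/(K-1)}\,\|g^{>2D}\|_{2K}^{1-1/(K-1)}\le2^{-D/(3K)}\le n^{-N-1}.
\]
Adding this to the bounds~\eqref{eq:low} proves both assertions.
\end{proof}

\begin{lemma}\label{lem:product}
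Let $A_1\times\dots\times A_K$ be a global rectangle of potential at most $N$, and let $\Phi=\prod_ig_{A_i}$. Then $\widehat\Phi(\emptyset)=1+o(1)$. There is a constant $C_K$ such that
\[
|\widehat\Phi(S)|\le\ell!\,(C_K/n)^\ell\qquad\text{whenever }|S|=2\ell\text{ and }1\le\ell\le N.
\]
\end{lemma}

\begin{proof}
Replace the factors by their truncations one at a time. Lemma~\ref{lem:tail} and H\"older's inequality give
\[
\Big\|\Phi-\prod_ig_{A_i}^{\le2d_0}\Big\|_1\le3K2^Kn^{-(d_0+1)/7}.
\]
The choice $d_0=0$ proves the first claim. For the second, take $d_0=7\ell$, so that the error is at most $n^{-\ell}$.

By~\eqref{eq:coef} and~\eqref{eq:spread}, the coefficient at $S$ of the truncated product has absolute value at most $\sum_{j=\ell}^{7K\ell}(5/n)^ja_j$. Here $a_j$ counts the tuples of matchings $(F_1,\dots,F_K)$ with $j$ edges in total whose union has $S$ as its set of odd-degree vertices.

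Each such tuple gives $2^jj!$ lists of $j$ oriented edges, each tagged with a player. To specify a list, choose the tags and a position for each element of $S$. Then pair up the other $2j-2\ell$ positions and choose a vertex for each pair. Hence
\[
a_j\le\frac{K^j}{2^jj!}\cdot\frac{(2j)!}{2^{j-\ell}(j-\ell)!}\,n^{j-\ell}
\le K^j\binom{2j}j\binom j\ell\,\ell!\,n^{j-\ell}\le(8K)^j\,\ell!\,n^{j-\ell}.
\]
The coefficient is therefore at most $2(40K)^{7K\ell}\,\ell!\,n^{-\ell}$ in absolute value.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:disc}}

Given $x$, each input has density $\prod_e(1+\rho y_ex_e)$ with respect to the uniform distribution on $\Omega$. Write $z_e$ for the label of $e\in Z$, and $\partial F$ for the set of odd-degree vertices of $F$. Then
\[
\frac{\Dyes(\mathcal R)}{\Dno(\mathcal R)}=\E_x\Big[\Phi(x)\prod_{e\in Z}(1+\rho z_ex_e)\Big]=\sum_{F\subseteq Z}\rho^{|F|}z^F\,\widehat\Phi(\partial F).
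\]
A set $F$ with $|\partial F|=2\ell$ is an edge-disjoint union of $\ell$ paths and some cycles, and $\ell\le N$. So these sets have total weight $\sum\rho^{|F|}\le e^{\cyc(Z)}\pth(Z)^\ell/\ell!$. By Lemma~\ref{lem:product}, the terms with $F\ne\emptyset$ contribute at most
\[
(e^{\cyc(Z)}-1)\,\widehat\Phi(\emptyset)+e^{\cyc(Z)}\sum_{\ell\ge1}\Big(\frac{C_K\,\pth(Z)}n\Big)^\ell=o(1)
\]
in absolute value. The term $F=\emptyset$ equals $1+o(1)$.\qed

\section{Approximating Max-Cut via Damped Walks}\label{sec:alg}

In this section we prove Theorem~\ref{thm:upper}, assuming a sampling lemma that is proved in Section~\ref{sec:step}. The notation is independent of the previous sections. We assume $m\ge1$, take $\eps$ sufficiently small, and set
\[
\lambda=6000\eps,\qquad\mu=\lambda/2,\qquad\theta=\frac{24000\lambda}{\ln(1/\eps)},\qquad\alpha=\frac1{100}.
\]

\subsection{Setup}

Add a loop of weight $2\eps m/n$ at every vertex. Let $P$ be the random walk matrix of the resulting graph. It is reversible, with stationary distribution
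\[
\pi(v)=\frac{\deg(v)+2\eps m/n}{2m(1+\eps)}\ge\frac\eps{2n}.
\]
A stationary step follows a uniformly random oriented edge of $G$ with probability $1/(1+\eps)$, and otherwise stays put. Inner products and means of functions on $[n]$ are taken with respect to $\pi$.

Let $R_+$ and $R_-$ be the sums of $\lambda(1-\lambda)^jP^j$ over even and odd $j\ge0$, respectively. Put
\[
R=R_++R_-,\qquad W=R_+-R_-=\lambda\big(I+(1-\lambda)P\big)^{-1},\qquad Q=\mu\sum_{j\ge0}(1-\mu)^jP^j.
\]
The matrices $R$ and $Q$ are stochastic, and $|W(v,u)|\le R(v,u)$. The operator $W$ is self-adjoint. Comparing eigenvalues shows that $0\prec W\preceq I$ and $I-W\preceq(I+P)/\lambda$.

For each vertex $c$, define
\[
L_c(v)=1+\frac{Q(v,c)}{\pi(c)},\qquad H_c=L_c^{1-\theta},\qquad w_c=\frac\alpha{H_c(c)}.
\]
Since $Q=\mu I+(1-\mu)PQ$, we have $PL_c\le L_c/(1-\mu)$. Summing a geometric series gives $RL_c\le2L_c$, and concavity then gives $RH_c\le2H_c$. So the following primitive is well defined.

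\begin{definition}
$\Step(v,c)$ returns the pair $(u,\sigma)\in[n]\times\{\pm1\}$ with probability
\[
\frac{R_\sigma(v,u)H_c(u)}{2H_c(v)},
\]
and fails with the remaining probability.
\end{definition}

\begin{lemma}\label{lem:step}
Let $\zeta=n^{-O(\theta)}$. Then $\Step(v,c)$ can be simulated to within total variation distance $\zeta$, using $O_\eps(n^{O(\theta)})$ passes and $O_\eps(n^{1/2+O(\theta)})$ space.
\end{lemma}

The proof is in Section~\ref{sec:step}.

\subsection{The Procedures}

We define mutually recursive procedures, in which every call uses fresh randomness. For $s\ge0$, the helper $\Child_s(v,c)$ calls $\Step(v,c)$. It returns $0$ if that call fails, and $\sigma\cdot\Eval_s(u,c)$ if that call returns $(u,\sigma)$.

At level $0$, let $\Eval_0(v,c)=\one\{v=c\}$ and $\Coin_0(v)=1$. Let $\Samp_0(v)$ return $(v,1)$ with probability $\alpha$ and fail otherwise. The procedures at level $s\ge1$ are as follows, where $\bar Y$ denotes the average of $Y_1,\dots,Y_{32}$.

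\begin{description}
\item[$\Eval_s(v,c)$.] Draw $Y_1,\dots,Y_{32}$ from $\Child_{s-1}(v,c)$. Return $4\bar Y\cdot\Coin_s(v)$.
\item[$\Prop_s(v)$.] Draw $(u,\sigma)$ with probability $R_\sigma(v,u)$ and call $\Samp_{s-1}(u)$. Fail if it fails. If it returns $(c,X)$, set $Y_1=\sigma X$ and draw $Y_2,\dots,Y_{32}$ from $\Child_{s-1}(v,c)$. Return $(c,\bar Y)$ with probability $\bar Y^2/(\frac1{32}\sum_iY_i^2)$, and fail otherwise.
\item[$\Coin_s(v)$.] Call $\Coin_{s-1}(v)$ once and $\Prop_s(v)$ seven times. Return $1$ if the coin is $1$ and all seven proposals fail. Otherwise return $0$.
\item[$\Samp_s(v)$.] Call $\Coin_{s-1}(v)$ once and $\Prop_s(v)$ eight times. If the coin is $1$ and exactly one proposal succeeds, with output $(c,Y)$, return $(c,4Y)$. Otherwise fail.
\end{description}

Let $T_s$ be the largest number of calls to $\Step$ and draws from $R$ made by one of these four procedures at level $s$. A proposal makes at most $32(1+T_{s-1})$ of them. Hence $1+T_s\le257(1+T_{s-1})$, and $T_s\le257^s$.

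Let $p_s(v)$ and $\ell_s(v)$ be the success probabilities of $\Prop_s(v)$ and $\Samp_s(v)$. Define
\[
r_s(v)=\E\,\Coin_s(v)=\prod_{j=1}^s(1-p_j(v))^7,\qquad f_{s,c}(v)=H_c(v)\,\E\,\Eval_s(v,c).
\]
We think of $f_{s,c}$ as the signal from $c$, of $\ell_s$ as the load, and of $r_s$ as the damping factor. For $s\ge1$ we have $\ell_s=8p_sr_s\le8p_s\prod_{j<s}(1-p_j)$. This sum telescopes, so at every vertex
\begin{equation}\label{eq:load}
\sum_{s\ge0}\ell_s(v)\le\alpha+8\le9.
\end{equation}

\begin{lemma}\label{lem:ident}
The following hold pointwise on $[n]$.
\begin{enumerate}
\item $f_{0,c}=H_c(c)\one_{\{c\}}$, and $f_{s,c}=2r_s\cdot Wf_{s-1,c}$ for $s\ge1$.
\item $\sum_cw_cf_{s,c}^2/H_c\le\ell_s$ for $s\ge0$.
\item $p_s\le\frac12\sum_cw_c(Wf_{s-1,c})^2/H_c+\frac1{32}R\ell_{s-1}$ for $s\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The mean of $\Child_{s-1}(v,c)$ is $Wf_{s-1,c}(v)/(2H_c(v))$, which gives item 1. For the other items, we prove by induction that
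\begin{equation}\label{eq:bias}
\Pr[\Samp_s(v)=(c,X)]=w_cH_c(v)\,X^2\,\Pr[\Eval_s(v,c)=X].
\end{equation}
The case $s=0$ is the definition of $w_c$. Assume~\eqref{eq:bias} for $s-1$. The probability that $\Prop_s(v)$ obtains the vertex $c$ and the value $Y_1=Y$ is
\begin{equation}\label{eq:first}
\sum_{u,\sigma}R_\sigma(v,u)\,w_cH_c(u)\,Y^2\,\Pr[\Eval_{s-1}(u,c)=\sigma Y]
=2w_cH_c(v)\,Y^2\,\Pr[\Child_{s-1}(v,c)=Y].
\end{equation}
So the tuple $(Y_1,\dots,Y_{32})$ has weight $2w_cH_c(v)Y_1^2$ relative to $32$ independent children. The rest of the procedure is symmetric in the $Y_i$, so we may replace $Y_1^2$ by $\frac1{32}\sum_iY_i^2$. The acceptance step turns this factor into $\bar Y^2$. Thus
\begin{equation}\label{eq:prop}
\Pr[\Prop_s(v)=(c,Y)]=2w_cH_c(v)\,Y^2\,\Pr[\bar Y=Y],
\end{equation}
where $\bar Y$ on the right is the average of independent children, as in $\Eval_s(v,c)$. Multiplying by $8(1-p_s(v))^7r_{s-1}(v)=8r_s(v)$ gives~\eqref{eq:bias} with $X=4Y$.

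Item 2 follows by summing~\eqref{eq:bias} and using $\E X^2\ge(\E X)^2$. For item 3, sum~\eqref{eq:prop} and use $\E\bar Y^2\le(\E Y)^2+\frac1{32}\E Y^2$, where $Y$ is one child. The first term gives the stated sum. For the second, note that~\eqref{eq:first} summed over $c$ and $Y$ equals $R\ell_{s-1}(v)$.
\end{proof}

We stop at level $t$, where
\[
\Lambda=\Big(\frac{2(2n/\eps)^\theta}{\alpha\mu}\Big)^{1/2},\qquad t=\lceil\log_{1.4}(2\Lambda)\rceil.
\]
Thus $257^t=O_\eps(n^{9\theta})$.

\subsection{A Large Cut Forces Damping}

The next proof uses a discrete form of the classical log-convexity argument for the heat equation.

\begin{lemma}\label{lem:complete}
If $\val(G)\ge1-2\eps$, then $\E_\pi r_t<0.9$.
\end{lemma}

\begin{proof}
Let $A_s$ be multiplication by $2r_s$, and let $M=A_tW\cdots A_1W$. We first show that $M$ cannot amplify much. By Lemma~\ref{lem:ident}(1), $w_cf_{t,c}(v)=\alpha M(v,c)$. We also have
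\[
H_c(c)\ge(\mu/\pi(c))^{1-\theta}\ge\mu\,(\eps/2n)^\theta/\pi(c),\qquad\sum_c\pi(c)L_c(v)=2.
\]
Hence $\sum_cw_cH_c(v)\le\alpha^2\Lambda^2$. By Cauchy--Schwarz, Lemma~\ref{lem:ident}(2) and $\ell_t\le1$, every $v$ satisfies
\begin{equation}\label{eq:row}
\sum_c|M(v,c)|\le\frac1\alpha\Big(\sum_cw_cH_c(v)\Big)^{1/2}\Big(\sum_c\frac{w_cf_{t,c}(v)^2}{H_c(v)}\Big)^{1/2}\le\Lambda.
\end{equation}

Now suppose that $\E_\pi r_t\ge0.9$, and let $x\in\{\pm1\}^n$ be a maximum cut. Then $\langle x,(I+P)x\rangle\le6\eps$. So $\langle x,(I-W)x\rangle\le10^{-3}$ and $\|x-Wx\|_2\le0.032$.

Set $y_0=x$ and $y_{j+1}=N_jy_j$, where $N_j=A_{t-j}W$. Consider the inner product $\langle a,b\rangle_W=\langle a,Wb\rangle$. We have $\langle a,N_jb\rangle_W=\langle Wa,A_{t-j}Wb\rangle$. So each $N_j$ is self-adjoint and positive semidefinite for this inner product. Moreover $N_{j+1}\succeq N_j$, because $r_s$ is nonincreasing in $s$. Let $\nu_j=\langle y_j,N_jy_j\rangle_W/\|y_j\|_W^2$. Then
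\[
\nu_0\ge2\|\sqrt{r_t}\,Wx\|_2^2\ge2(\sqrt{0.9}-0.032)^2>\sqrt{2.8}.
\]
Cauchy--Schwarz gives $\|y_{j+1}\|_W\ge\nu_j\|y_j\|_W$. The moments of a positive semidefinite operator are log-convex, so
\[
\nu_{j+1}\ge\frac{\langle y_j,N_j^3y_j\rangle_W}{\langle y_j,N_j^2y_j\rangle_W}\ge\nu_j.
\]
It follows that $\|y_t\|_W^2\ge0.999\cdot2.8^t$.

On the other hand, $Wy_t=M^*Wx$, where $M^*$ is the adjoint in $L^2(\pi)$. Also $\|y_t\|_\infty\le2^t$ and $\|Wx\|_\infty\le1$. So~\eqref{eq:row} gives
\[
\|y_t\|_W^2=\langle My_t,Wx\rangle\le2^t\Lambda.
\]
These two bounds contradict $1.4^t\ge2\Lambda$.
\end{proof}

\subsection{Damping Certifies a Cut}

\begin{lemma}\label{lem:sound}
If $\E_\pi r_t\le0.95$, then $\val(G)>1/2+\eps$.
\end{lemma}

\begin{proof}
Define vectors $\varphi(v)$ and $\psi(v)$, with coordinates $i=(s,c)$ for $0\le s<t$ and $c\in[n]$, by
\[
\varphi_i(v)=\sqrt{w_c/H_c(v)}\;f_{s,c}(v),\qquad\psi_i(v)=\sqrt{w_c/H_c(v)}\;Wf_{s,c}(v).
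\]
By Lemma~\ref{lem:ident}(2) and~\eqref{eq:load}, $|\varphi(v)|^2\le9$. For any $f$, Cauchy--Schwarz gives
\[
(Wf)^2\le RH_c\cdot R(f^2/H_c)\le2H_c\cdot R(f^2/H_c).
\]
Hence $|\psi(v)|^2\le18$.

Let $(v,u)$ be a stationary step of $P$. For $i=(s,c)$ put $a_i=H_c(u)/H_c(v)$, and define
\[
S_b=\sum_i\E\big[a_i^b\,\psi_i(v)^2\big].
\]
By H\"older's inequality, $S_b$ is log-convex in $b$.

\paragraph{The vectors are not small.}
Let $\bar p=\sum_{s=1}^t\E_\pi p_s$. Since $1-r_t\le7\sum_sp_s$, we have $\bar p\ge1/140$. Summing Lemma~\ref{lem:ident}(3) and using $\ell_s\le8p_s$ gives $\bar p\le S_0/2+(\alpha+8\bar p)/32$. Therefore $0.01\le S_0\le18$.

\paragraph{Neighboring vectors are negatively correlated.}
The identity $(I+(1-\lambda)P)Wf=\lambda f$ can be written as
\[
\psi_i(v)+(1-\lambda)\,\E\big[\sqrt{a_i}\,\psi_i(u)\bigm|v\big]=\lambda\varphi_i(v).
\]
Multiply by $\psi_i(v)$, sum over $i$, and average over $v$. Since $\langle\varphi(v),\psi(v)\rangle\le13$, we get
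\[
\sum_i\E\big[\sqrt{a_i}\,\psi_i(u)\psi_i(v)\big]\le-S_0+26\lambda.
\]
Consequently
\begin{equation}\label{eq:delta}
0\le\Delta:=\sum_i\E\big(\psi_i(u)+\sqrt{a_i}\,\psi_i(v)\big)^2\le S_1-S_0+52\lambda.
\end{equation}
The inequality $PL_c\le L_c/(1-\mu)$ gives $S_{1/(1-\theta)}\le(1+\lambda)S_0$. By log-convexity, $S_1\le(1+\lambda)S_0$ as well. So~\eqref{eq:delta} yields both
\[
\Delta\le70\lambda\qquad\text{and}\qquad S_1\ge(1-5200\lambda)S_0.
\]
Let $\tau=2\theta/(1+\theta)\ge\theta$, so that $1=\tau\cdot\frac12+(1-\tau)\cdot\frac1{1-\theta}$. Log-convexity gives $S_1\le S_{1/2}^\tau S_{1/(1-\theta)}^{1-\tau}$. Hence
\[
\frac{S_{1/2}}{S_0}\ge\Big(\frac{1-5200\lambda}{1+\lambda}\Big)^{1/\tau}\ge e^{-6000\lambda/\theta}=\eps^{1/4}.
\]
This is the step that determines our choice of $\theta$. For small $\eps$, Cauchy--Schwarz now gives
\[
\E\langle\psi(u),\psi(v)\rangle\le-S_{1/2}+\sqrt{S_0\Delta}\le-\eps^{1/4}/200.
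\]
Loops contribute nonnegatively to the left side. So the same bound holds when $\{u,v\}$ is a random edge of $G$.

\paragraph{Rounding.}
We use truncated Gaussians, as in~\cite{CW04}. Put $\beta=\eps^{1/4}/3600$ and $B=2/\beta$. Let $\xi_v$ be the inner product of $\psi(v)/\sqrt{18}$ with a standard Gaussian vector. Each $\xi_v$ has variance at most $1$, and $\E\,\xi_u\xi_v\le-\beta$ over a random edge.

Let $\bar\xi_v$ be $\xi_v$ clipped to $[-B,B]$. Then $|\xi_v-\bar\xi_v|\le\xi_v^2/(4B)$, which has $2$-norm at most $1/(2B)$. Hence $\E\,\bar\xi_u\bar\xi_v\le-\beta+1/B=-\beta/2$. Choose signs $x_v$ independently with means $\bar\xi_v/B$. The expected fraction of edges cut is at least $1/2+\beta^3/16$. For small $\eps$ this exceeds $1/2+\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

Count the edges in one pass. Draw $4000$ independent vertices from $\pi$ and run $\Coin_t$ on each. Output $(1/2+\eps)m$ if at most a $0.925$ fraction of the coins equal $1$. Otherwise output $m/2$.

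By Hoeffding's inequality, the observed fraction is within $0.025$ of $\E_\pi r_t$ with probability at least $0.98$. Suppose that it is. If the output is $(1/2+\eps)m$, then Lemma~\ref{lem:sound} gives $(1/2+\eps)m\le\mathrm{OPT}\le m$. If the output is $m/2$, then Lemma~\ref{lem:complete} gives $m/2\le\mathrm{OPT}<(1-2\eps)m$. In both cases the output is a $(1/2+\eps)$-approximation.

A draw from $\pi$ takes one pass, and so does a step of $P$, by reservoir sampling. A draw from $R$ takes $O_\eps(\log n)$ passes, up to error $n^{-10}$. We simulate each call to $\Step$ by Lemma~\ref{lem:step} with $\zeta=10^{-6}\cdot257^{-t}$. There are at most $4000\cdot257^t$ calls, so the total simulation error is below $0.01$.

The calls run one after another and reuse their space. The recursion stack takes $\mathrm{polylog}(n)$ bits. In total we use $O_\eps(n^{O(\theta)})$ passes and $O_\eps(n^{1/2+O(\theta)})$ space.\qed

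\section{Simulating $\Step$ in a Stream}\label{sec:step}

\subsection{Sampling Walks with a Prescribed Endpoint}

For a walk $\gamma=(\gamma_0,\dots,\gamma_j)$, let $\wt(\gamma)=(1-\mu)^j\prod_iP(\gamma_{i-1},\gamma_i)$. A \emph{$\mu$-walk} from $v$ is a random walk from $v$ with law $\mu\cdot\wt$. Its endpoint has law $Q(v,\cdot)$. Define a measure on the walks from $v$ by
\[
\mathcal B(\gamma)=\mu\,\wt(\gamma)\Big(1+\frac{\one\{\gamma\text{ ends at }c\}}{\pi(c)}\Big).
\]
Its total mass is $L:=L_c(v)$. The next lemma adapts the bidirectional PageRank estimator of Lofgren, Banerjee and Goel~\cite{LBG15}.

\begin{lemma}\label{lem:bridge}
Given $v$, $c$ and $\xi\in[1/n,1/2]$, one can output a number $\widehat L\ge1$ with $\E|\widehat L/L-1|\le\xi$, and a walk whose law is within total variation distance $\xi$ of $\mathcal B/L$. This takes $O_\eps(\log n)$ passes and $O_\eps(\xi^{-2}\sqrt n\,\mathrm{polylog}\,n)$ space.
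\end{lemma}

\begin{proof}
One pass suffices for each of the following tasks: finding the degrees of all stored vertices; advancing all stored walks by a step; and evaluating $\sum_ag(a)P(a,w)$ at all stored vertices $w$, for a stored function $g$. We ignore walks longer than $20\ln n/\mu$ and compute with $\mathrm{polylog}(n)$ bits of precision. This causes an error of $O_\eps(n^{-10})$.

Let $U$ consist of $v$ and the endpoints of $\lceil40\sqrt n\ln n/\eps\rceil$ independent $\mu$-walks from $v$. Since $\pi(w)\ge\eps/(2n)$, with probability at least $1-n^{-19}$ we have
\[
Q(v,w)\le\sqrt n\,\pi(w)\qquad\text{for all }w\notin U.
\]
We always have $\widehat L=O_\eps(n)$, so the exceptional event is negligible. Fix such a set $U$.

Let $g(w)$ be the total weight of the walks from $v$ to $w$ whose vertices, except possibly the last, lie in $U$. Then $\mu g(w)\le Q(v,w)$. We compute $g$ on $U$ by dynamic programming, with one pass and one stored table for each length. One more pass then evaluates $g$ on any stored set. The same tables let us draw one of the walks counted by $g(w)$ with probability proportional to its weight: choose its length, and then choose its vertices backwards, one per pass.

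The measure $\mathcal B$ is the sum of three parts. The first is the law of a $\mu$-walk from $v$, of mass $1$. The second comes from walks to $c$ that stay inside $U$, and has mass $\one\{c\in U\}\mu g(c)/\pi(c)$. We know both masses and can sample from both parts.

The third part comes from walks to $c$ that leave $U$. Cut such a walk at its first vertex $w\notin U$, and call the second piece $\gamma'$. By reversibility, $\wt(\gamma')/\pi(c)$ equals the weight of the reversal of $\gamma'$ divided by $\pi(w)$. So the third part is the expectation of the following weighted sample. Run a $\mu$-walk from $c$, and let $w$ be its endpoint. Reverse it, prepend a random walk counted by $g(w)$, and assign the weight
\[
\one\{w\notin U\}\,g(w)/\pi(w)\le\sqrt n/\mu.
\]

Replace the third part by the average of $n_1=\lceil4\sqrt n/(\mu\xi^2)\rceil$ independent weighted samples. Call the resulting measure $\widehat{\mathcal B}$ and its mass $\widehat L$. Then $\E\widehat{\mathcal B}=\mathcal B$, and
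\[
\mathrm{Var}\,\widehat L\le\frac{\sqrt n\,L}{\mu n_1}\le\frac{\xi^2L^2}4.
\]
Output $\widehat L$ and a walk drawn from $\widehat{\mathcal B}/\widehat L$. Only the selected sample needs its first piece drawn. Finally,
\[
\big\|\E[\widehat{\mathcal B}/\widehat L]-\mathcal B/L\big\|_1\le\E|1-\widehat L/L|\le\xi/2.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:step}}

Suppose first that Lemma~\ref{lem:bridge} were exact. Draw $\gamma$ from $\mathcal B/L_c(v)$. Independently choose $j\ge0$ with probability $\frac\lambda2\big(\frac{1-\lambda}{1-\mu}\big)^j$; these probabilities sum to $1-\mu$. If no $j$ is chosen, or if $\gamma$ has fewer than $j$ steps, set $\omega=0$. Otherwise set
\[
u=\gamma_j,\qquad\sigma=(-1)^j,\qquad\omega=\big(L_c(v)/L_c(u)\big)^\theta\le\omega_{\max}:=(3n/\eps)^\theta.
\]
The walks with at least $j$ steps and $\gamma_j=u$ have $\mathcal B$-measure $(1-\mu)^jP^j(v,u)L_c(u)$. So the expected weight placed on the pair $(u,\sigma)$ is
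\[
\frac{R_\sigma(v,u)L_c(u)}{2L_c(v)}\Big(\frac{L_c(v)}{L_c(u)}\Big)^\theta=\frac{R_\sigma(v,u)H_c(u)}{2H_c(v)}.
\]
This is the probability with which $\Step(v,c)$ returns $(u,\sigma)$. In particular, $\E\omega\le1$.

Repeat the experiment $n_2$ times. Return the $i$th pair with probability $\omega_i/\max\{n_2,\sum_{i'}\omega_{i'}\}$, and fail with the remaining probability. With the denominator $n_2$ the output probabilities would be exactly right. So the total variation error is at most
\[
\E\Big(\frac1{n_2}\sum_i\omega_i-1\Big)_+\le\frac{\omega_{\max}}{\sqrt{n_2}}.
\]

Now obtain the walks and the values of $L_c$ from separate runs of Lemma~\ref{lem:bridge}. Except with probability $O(n_2\sqrt\xi)$, all walks can be coupled with exact ones and all estimates are within a factor $1\pm\sqrt\xi$. In that case each selection probability changes by a factor $1\pm O(\sqrt\xi)$. The total error is therefore $O(\omega_{\max}/\sqrt{n_2}+n_2\sqrt\xi)$. This is at most $\zeta$ for suitable $n_2$ and $1/\xi$ that are polynomial in $\omega_{\max}/\zeta$. Both are $O_\eps(n^{O(\theta)})$, and $\xi\ge1/n$ when $\eps$ is small.\qed

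\begin{remark}
On a regular graph of bounded degree, $m$ and $\pi$ are known in advance, and each pass uses only the edges at stored vertices. So the algorithm also distinguishes value at least $1-2\eps$ from value at most $1/2+\eps$ with $n^{1/2+O(\eps/\log(1/\eps))}$ adjacency-list queries. This answers the question of~\cite{FR26} for such graphs.
\end{remark}

\appendix
\section{Theorem~\ref{thm:comm} Implies Theorem~\ref{thm:lower}}\label{app}

The reduction is the standard one~\cite{KKS15,KK19,FMW25}. By decreasing $c$ we may assume $\eps\le1/8$, and by adding isolated vertices we may assume $4\mid n$. Take
\[
K=\lceil256/\eps^2\rceil,\qquad\rho=1-2\eps,\qquad\kappa=\frac{\ln(1/\rho)}{\ln K}\in\Big[\frac{2\eps}{5\ln(1/\eps)},\frac12\Big].
\]
Each player contributes to the stream the edges that they hold with label $-1$. Put $m_0=Kn/8$.

\paragraph{The yes case.}
Given the matchings, the sum of $x_e$ over all $Kn/4$ edges has mean $0$ and variance $O_K(n)$. So with probability $1-o(1)$, the partition $x$ cuts $m_0+o(n)$ of these edges. Each of them is streamed independently with probability $(1+\rho)/2=1-\eps$. Thus $\mathrm{OPT}\ge(1-\eps-o(1))m_0$ with probability $1-o(1)$.

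\paragraph{The no case.}
With probability $1-o(1)$ the stream has $(1+o(1))m_0$ edges. Fix $x$, and let $Y(x)$ be the number of streamed edges that $x$ cuts minus the number that it does not cut. Reveal the $Kn/4$ labeled edges one at a time.

Each new edge is a uniform pair from a set of $n'\ge n/2+2$ vertices, and it is streamed with probability $1/2$. It changes $Y(x)$ by at most $1$, with conditional mean at most $1/(2(n'-1))\le1/n$. The Azuma--Hoeffding inequality gives
\[
\Pr\big[Y(x)\ge K+n\sqrt K\big]\le e^{-2n}.
\]
By a union bound over $x$, with probability $1-o(1)$ we have
\[
\mathrm{OPT}\le\big(1/2+4/\sqrt K+o(1)\big)m_0\le\big(1/2+\eps/4+o(1)\big)m_0.
\]

\paragraph{The protocol.}
Since $(1/2+\eps)(1-\eps)\ge1/2+3\eps/8$, a $(1/2+\eps)$-approximation distinguishes the two cases with advantage at least $1/3-o(1)$. The players can simulate a $k$-pass, $s$-space algorithm by passing its memory from one to the next. This costs at most $Kks+1$ bits. Theorem~\ref{thm:comm} therefore gives $s=\Omega_\eps(n^{1/2+\kappa/11}/k)$.\qed

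\end{document}
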